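\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rema}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\def\<{\langle}
\def\>{\rangle}
\def\D{\overline{\Delta}}
\def\eps{\varepsilon}

\begin{document}

\title{On the Bounded Subsolution Problem over Closed K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This note gives a negative answer to the bounded subsolution problem for the Monge-Amp\`ere equation over closed K\"ahler manifolds. The problem asks whether a measure of the correct total mass, dominated by a multiple of the Monge-Amp\`ere measure of a bounded potential, must itself have a bounded potential.

\begin{theo}\label{main}
Let $(X,\omega)$ be any closed connected K\"ahler manifold of dimension $n\geqslant 2$, and let $\eta>0$. There are a continuous $\omega$-plurisubharmonic function $\psi$ with $|\psi|\leqslant\eta$ and $\omega_\psi\geqslant\omega/2$, and a smooth function $f$ with
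$$0<f\leqslant A,\qquad \int_X f\,\omega_\psi^n=\int_X\omega^n,$$
where $A$ depends only on $n$, such that the equation
\begin{equation}\label{MA}
(\omega+dd^c\varphi)^n=f\,\omega_\psi^n
\end{equation}
has the following properties:

(1) It has no solution in $PSH_\omega(X)\cap L^\infty(X)$.

(2) Over every coordinate ball, its right hand side is the Monge-Amp\`ere measure of a bounded plurisubharmonic function.

Moreover:

(3) If $\psi$ is only required to be bounded and $\omega$-plurisubharmonic, there are equations (\ref{MA}) with the correct total mass, with no bounded solution, and with $f$ arbitrarily close to $1$ in $C^\infty(X)$.
\end{theo}

The statement is stronger than a single counterexample in two respects:

i) the failure occurs on every manifold of dimension at least two, in every K\"ahler class;

ii) it occurs even for a continuous subsolution and a smooth positive density.\\

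Our conventions are $dd^c=\sqrt{-1}\partial\bar\partial$ and $\omega_\psi=\omega+dd^c\psi$. Monge-Amp\`ere measures of bounded functions are taken in the sense of Bedford and Taylor \cite{BT}. A coordinate ball is a Euclidean ball whose closure lies in a chart.\\

The problem comes from Ko{\l}odziej's theorem \cite{K95} that, in a strictly pseudoconvex domain, a bounded subsolution of the Dirichlet problem yields a bounded solution. Ko{\l}odziej and Nguyen extended that theorem to compact Hermitian manifolds with nonempty boundary \cite{KN23}. Over closed manifolds the question is part of the problem of describing the range of the Monge-Amp\`ere operator on bounded potentials, for which we refer to the survey \cite{DGZ}.

The positive results in the closed case need more control of the measure. Densities in $L^p$, $p>1$, with respect to a smooth volume form have bounded potentials, by Ko{\l}odziej \cite{K98} for K\"ahler classes and by Zhang \cite{Z} for pullbacks of K\"ahler forms under generically finite maps to projective space. If $\psi$ is H\"older continuous, then (\ref{MA}) has a H\"older continuous solution for all normalized densities $f\in L^p(\omega_\psi^n)$; see \cite{DDG} and also \cite{DN}. Dini type conditions on a subsolution are treated, for domains, in \cite{KN20}. For general bounded $\psi$ there is a finite energy solution \cite{GZ}, unique up to a constant \cite{Di}. Theorem \ref{main} shows that this solution can be unbounded. We know of no earlier such example.

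\begin{rema}
The restriction $n\geqslant2$ is necessary. If $n=1$ and $\omega_\varphi\leqslant A\omega_\psi$, then $A\psi-\varphi$ is quasi-subharmonic. It is therefore bounded above, and so $\varphi$ is bounded.
\end{rema}

\section{Idea of the Construction and Preparation}

\subsection{Idea of Construction}

Zhang observed in \cite{Z} that coordinate balls are too small when the form degenerates. Pluripotential estimates should then be made on larger domains which contain the degenerate directions. Zhang also converts local plurisubharmonic functions into global ones by gluing with a logarithm at a very small scale.

Both devices have loose analogues here, in the opposite direction. Our background form is K\"ahler, but $\omega_\varphi$ is free to degenerate along a curve. So we apply the comparison principle on a thin tube around a long holomorphic disc, which may wind through $X$ many times.

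Let $g$ be roughly a potential of $\omega$ along the disc, vanishing near its boundary and equal to $-R$ at its centre. Let $\tau$ be a function of the type $-\log(-\log|w|)$ in the normal variables, and let $a>0$ be small. A large fixed multiple of $\max(g,a\tau)$ is deeper than the potential of $\omega$ by an amount comparable to $R$. Its Monge-Amp\`ere measure lies on the hypersurface $g=a\tau$. Any $\varphi$ whose measure dominates this one is forced down by about $R$.

Now suppose that the gradient of $g$ is controlled by its complex Hessian, a condition familiar from Donnelly and Fefferman \cite{DF}. Then a comparable measure is also produced by a bounded function of $g/a-\tau$, of size only $a$. In a coordinate ball $R$ cannot be large, because $\omega$ has a bounded potential there. Over a closed manifold we will find discs with $R\to\infty$ and $a\to0$.

\subsection{Preparation}

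For a real function $h$ write $\<h\>=\sqrt{-1}\partial h\wedge\bar\partial h$. Lengths and inner products $(\cdot,\cdot)$ of $(1,0)$-vectors are taken with respect to $\omega$. The unit disc is $\Delta$. A map is holomorphic on $\D$ if it is holomorphic in a neighbourhood of $\D$. Stein open sets may be disconnected. We use four standard facts.\\

(P1) \cite{BT} Let $u,v$ be bounded plurisubharmonic functions on a bounded domain $D\subset\mathbb C^n$. If $dd^cv\geqslant dd^cu$, then $(dd^cv)^n\geqslant(dd^cu)^n$. If $(dd^cv)^n\geqslant(dd^cu)^n$ and $\limsup(v-u)\leqslant0$ at $\partial D$, then $v\leqslant u$.\\

(P2) \cite{Roy} A holomorphic immersion $F:\D\to X$ extends to a locally biholomorphic map $\Phi$ from a neighbourhood of $\D\times\{0\}$ in $\mathbb C\times\mathbb C^{n-1}$ to $X$. To reduce this to the case of an embedding, pull the complex structure back to a smooth tubular neighbourhood of the disc.\\

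(P3) \cite{Siu} A Stein analytic subset of a complex manifold has a basis of Stein neighbourhoods. In particular, this holds for an irreducible noncompact curve.\\

(P4) \cite{De} There is a real analytic map $(x,\xi)\mapsto E_x(\xi)$, from a neighbourhood of the zero section of $T^{1,0}X$ to $X$, which is holomorphic in $\xi$ and satisfies $E_x(0)=x$ and $dE_x(0)=\mathrm{id}$. It is obtained from the exponential map of a real analytic metric by keeping, in holomorphic coordinates, the terms of the Taylor series which are free of $\bar\xi$.

\section{Apriori Upper Estimate along a Disc}

\begin{defi}
Let $0<a<1$ and $R>0$. Let $F:\D\to X$ be a holomorphic immersion which takes no value more than twice. Let $q$ be a smooth increasing function of $|y|^2$ with $q(0)=0$. We say that $(F,q)$ satisfies Condition $(D)$ with parameters $a,R$ if $q(1)\geqslant R+1$ and, on $\D$,
$$\tfrac1{100}\,dd^cq\leqslant F^*\omega\leqslant100\,dd^cq,\qquad \<q\>\leqslant a\,dd^cq.$$
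\end{defi}

We first draw the consequence of this condition. The existence of such discs is proved in Subsection \ref{condD}.

\begin{prop}\label{well}
There is $A=A(n)\geqslant2$ with the following property. Suppose $(F,q)$ satisfies Condition $(D)$, and let $V$ be a neighbourhood of $F(\D)$. Then there are a compact set $Z\subset V$ and a continuous function $\psi$ on $X$, supported in $Z$, with
$$-a\leqslant\psi\leqslant0,\qquad\omega_\psi\geqslant\omega/2,$$
such that every bounded $\omega$-plurisubharmonic function $\varphi\leqslant0$ with $\omega_\varphi^n\geqslant A\,\omega_\psi^n$ on the interior of $Z$ satisfies
$$\varphi(F(0))\leqslant1-R.$$
\end{prop}

In the proof, $C,C_1,c_1$ denote positive absolute constants. A parameter $\eps\in(0,1)$ will be chosen last, and how small it has to be depends on all the data.

\subsection{Coordinates on the Tube}

Take $\Phi$ from (P2), with coordinates $(y,w)\in\mathbb C\times\mathbb C^{n-1}$, and write $\omega$ for $\Phi^*\omega$. Put
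$$g=q(y)-q(1)+a,\qquad G=dd^cg,\qquad\beta=dd^c|w|^2.$$
Then $g\leqslant a$, with equality for $|y|=1$. Also $g(0)\leqslant-R$ and $\<g\>\leqslant aG$.

Let $U=\D\times\{|w|\leqslant r\}$ with $r<e^{-1}$ small, so that $Z:=\Phi(U)\subset V$. We may assume that $\Phi$ takes no value more than twice on $U$. Otherwise, letting $r\to0$ and using the local injectivity of $\Phi$, we would find three distinct points of $\D$ with the same image under $F$.

Along $w=0$, the forms $200G-\omega$ and $200\omega-G$ are positive on the kernel of $\beta$. So, after decreasing $r$, there is $\Lambda\geqslant1$ such that on $U$
\begin{equation}\label{tube}
\omega\leqslant200G+\Lambda\beta,\qquad G\leqslant200\omega+\Lambda\beta,\qquad\beta\leqslant\Lambda\omega.
\end{equation}

For $w\neq0$ define
$$L=-\log|w|^2,\qquad\tau=-\log(\eps L),\qquad s=\frac ga-\tau,\qquad T=dd^c\tau.$$
We have $T=L^{-2}\<L\>-L^{-1}dd^cL$, where $-dd^cL\geqslant0$ and $\<L\>-dd^cL=e^L\beta$. Since $L\geqslant1$, it follows that
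\begin{equation}\label{T}
T\geqslant\<\tau\>,\qquad T\geqslant e^LL^{-2}\beta,\qquad a\<s\>\leqslant2(G+aT).
\end{equation}
Finally, $g\leqslant a$ gives
\begin{equation}\label{L}
e^s\leqslant e\,\eps L.
\end{equation}
Thus for any fixed $b\in\mathbb R$, we have $L\to\infty$ uniformly on $\{s\geqslant b\}$ as $\eps\to0$.

\subsection{The Barrier}

Fix a smooth convex function $m$ with $m(x)=0$ for $x\leqslant-1$ and $m(x)=x$ for $x\geqslant1$. Then $0\leqslant m'\leqslant1$ and $m(x)\geqslant\max(0,x)$. Set
$$u=201\bigl(g+a\,m(-s)\bigr).$$
This function equals $201g$ where $s\geqslant1$, so it is smooth across $w=0$. It equals $201a\tau$ where $s\leqslant-1$, and everywhere $u\geqslant201\max(g,a\tau)$. By (\ref{T}),
\begin{equation}\label{ddu}
0\leqslant dd^cu=201\bigl((1-m')G+m'aT+m''a\<s\>\bigr)\leqslant C(G+aT).
\end{equation}

Consider the two open subsets of $U$
$$D=\{g<0,\ |w|^2<e^{-1/\eps}\},\qquad S=\{g<0,\ |s|<2\}.$$
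The set $D$ is the product of a disc and a ball. For small $\eps$, both $\overline D$ and $S$ lie in $\{|w|<r/2\}$.

At each point of $\partial D$ either $g=0$ or $\tau=0$. Near each point of $D\setminus S$ the function $u$ depends only on $y$ or only on $w$. As $n\geqslant2$, we obtain
\begin{equation}\label{barrier}
u\geqslant0\ \text{ on }\partial D,\qquad(dd^cu)^n=0\ \text{ on }D\setminus S,\qquad u(0,0)=201g(0).
\end{equation}
For small $\eps$, (\ref{T}) and (\ref{L}) give $\Lambda\beta\leqslant aT$ on $S$. Hence (\ref{tube}) and (\ref{ddu}) give
\begin{equation}\label{upper}
dd^cu\leqslant C(\omega+aT)\qquad\text{on }S.
\end{equation}

\subsection{Bound the Barrier by a Small Potential}

Let $H(s)=(1+e^{-s/4})^{-1}$. It satisfies
$$0<H<1,\qquad H'=\tfrac14H(1-H),\qquad|H''|\leqslant\tfrac14H'.$$
Fix a smooth function $\kappa_0:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[\frac12,\infty)$. Put $\kappa=\kappa_0^2$ and
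$$\Psi=-a\,\kappa(g/a)\,H(s).$$
This extends continuously to $w=0$, and $-a\leqslant\Psi\leqslant0$.

We estimate the three terms of $dd^c\Psi$ for $w\neq0$, using (\ref{T}) and $\<g\>\leqslant aG$. Below, $\kappa$, $\kappa_0$ and their derivatives are evaluated at $g/a$. First,
$$\kappa\,dd^c(-aH)=\kappa\bigl(H'(aT-G)-H''a\<s\>\bigr)\geqslant\kappa H'\bigl(\tfrac12aT-\tfrac32G\bigr).$$
Second,
$$-aH\,dd^c\kappa=-H\bigl(\kappa'G+a^{-1}\kappa''\<g\>\bigr)\geqslant-H(|\kappa'|+|\kappa''|)G.$$
Third, by the Cauchy-Schwarz inequality and $\kappa'=2\kappa_0\kappa_0'$,
\begin{align*}
-2\kappa'H'\,\mathrm{Re}\bigl(\sqrt{-1}\partial g\wedge\bar\partial s\bigr)
&\geqslant-H'\Bigl(\frac\kappa8\,a\<s\>+32(\kappa_0')^2\frac{\<g\>}a\Bigr)\\
&\geqslant-H'\Bigl(\frac\kappa4(G+aT)+32(\kappa_0')^2G\Bigr).
\end{align*}
Adding these and using $H'\leqslant H$, we get
\begin{equation}\label{ddPsi}
dd^c\Psi\geqslant\tfrac14\kappa H'aT-kH\,G,\qquad k=2\kappa+|\kappa'|+|\kappa''|+32(\kappa_0')^2.
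\end{equation}
The function $k$ is continuous, is bounded by an absolute constant, and vanishes wherever $\kappa$ does.

To replace $G$ by $\omega$ we need to absorb the term $\Lambda\beta$ in (\ref{tube}). We claim that for small $\eps$
\begin{equation}\label{absorb}
kH\Lambda\beta\leqslant\omega+\tfrac18\kappa H'aT.
\end{equation}
Where $kH\leqslant\Lambda^{-2}$, this follows from $\beta\leqslant\Lambda\omega$. On the remaining set, both $H$ and $\kappa$ have positive lower bounds independent of $\eps$. So $s$ is bounded below there, and $L\to\infty$ uniformly as $\eps\to0$. By (\ref{L}) we also have $1-H\geqslant(1+(eL)^{1/4})^{-1}$. Therefore (\ref{T}) gives, on that set,
$$\kappa H'aT\geqslant\nu\,e^LL^{-9/4}\beta$$
with $\nu>0$ independent of $\eps$. This proves (\ref{absorb}).

Combining (\ref{tube}), (\ref{ddPsi}) and (\ref{absorb}), we find an absolute constant $C_1\geqslant1$ with
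\begin{equation}\label{final}
dd^c\Psi\geqslant\tfrac18\kappa H'aT-C_1\omega\qquad\text{for }w\neq0.
\end{equation}
Since $\Psi$ is continuous, the inequality $dd^c\Psi\geqslant-C_1\omega$ extends across $w=0$.

Let $\Theta(w)\in[0,1]$ be a smooth cutoff, equal to $1$ for $|w|\leqslant r/2$ and compactly supported in $|w|<r$. On $r/2\leqslant|w|\leqslant r$, the $C^2$ norm of $\Psi$ is $O(\eps^{1/4})$. So for small $\eps$ the function $\Theta\Psi$ satisfies $dd^c(\Theta\Psi)\geqslant-C_1\omega$. Its support is compact in the interior of $U$. Define
$$\psi(x)=\frac1{4C_1}\sum_{z\in U,\ \Phi(z)=x}(\Theta\Psi)(z).$$
Locally on $X$, this is a sum of at most two continuous functions, each with $dd^c\geqslant-\omega/4$. Hence $\psi$ is continuous and supported in $Z$, with $-a\leqslant\psi\leqslant0$ and $\omega_\psi\geqslant\omega/2$.

On $S$ we have $\Theta=\kappa=1$, and $H'$ is bounded below by an absolute constant. Apply (\ref{final}) to the summand coming from the given point of $S$, and the bound $-\omega/4$ to the other summand, if there is one. With (\ref{upper}), this gives
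$$\Phi^*\omega_\psi\geqslant\tfrac12\omega+c_1aT\geqslant C^{-1}dd^cu\qquad\text{on }S.$$
By (P1) and (\ref{barrier}), we conclude that for $A=\max(2,C^n)$
\begin{equation}\label{dom}
A\,\Phi^*(\omega_\psi^n)\geqslant(dd^cu)^n\qquad\text{on }D.
\end{equation}

\subsection{Conclusion}

Let $\varphi$ be as in Proposition \ref{well}, and put
$$v=\varphi\circ\Phi+200g+\Lambda|w|^2-1.$$
By (\ref{tube}), $v$ is bounded and plurisubharmonic near $\overline D$, with $dd^cv\geqslant\Phi^*\omega_\varphi$. The open set $\Phi(D)$ lies in the interior of $Z$. So (P1) and (\ref{dom}) give
$$(dd^cv)^n\geqslant\Phi^*(\omega_\varphi^n)\geqslant(dd^cu)^n\qquad\text{on }D.$$
If $\Lambda e^{-1/\eps}\leqslant1$, then $v\leqslant0$ on $\overline D$, while $u\geqslant0$ on $\partial D$. The comparison principle now gives $v\leqslant u$ in $D$. At the origin this reads
$$\varphi(F(0))+200g(0)-1\leqslant201g(0).$$
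Thus $\varphi(F(0))\leqslant1+g(0)\leqslant1-R$, and Proposition \ref{well} is proved.\qed

\subsection{Condition $(D)$}\label{condD}

We need infinitely many discs with disjoint tubes. The next statement allows us to choose them one after another.

\begin{prop}\label{discs}
Let $W\subset X$ be a Stein open set and $K\subset W$ a compact set. For all $a\in(0,1)$ and $R>0$, there is a pair $(F,q)$ satisfying Condition $(D)$ such that $F(\D)\cap K=\varnothing$ and $K\cup F(\D)$ lies in a Stein open subset of $X$.
\end{prop}

The disc is built by repeatedly attaching small discs along its boundary and substituting $y^N$ for their parameter. This is the method of Poletsky \cite{Po}, Bu and Schachermayer \cite{BS} and Rosay \cite{Ros}. The way of staying outside a pseudoconvex domain goes back to Forstneri\v c and Globevnik \cite{FG}, and the gluing is a simple case of the gluing of sprays in \cite{Fo}. We need two-sided bounds for the derivative which do not deteriorate with the number of steps, so we give the argument in full.

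Call $(F,q)$ \emph{admissible} if $F:\D\to X$ is holomorphic,
$$q=\sum_{j=1}^\ell\delta_j^2|y|^{2N_j},\qquad\delta_j>0,\quad N_j\in\mathbb Z_{>0},\quad N_1=1,$$
and, with $Q=q_{y\bar y}>0$,
\begin{equation}\label{adm}
\begin{gathered}
\frac1{100}<\frac{|F'|^2}Q<100\quad\text{and}\quad|q_y|^2<aQ\quad\text{on }\D,\\
\frac12<\frac{|F'|^2}Q<2\quad\text{on }\partial\Delta.
\end{gathered}
\end{equation}
In particular $F$ is an immersion.

\begin{lemm}\label{step}
Let $(F,q)$ be admissible and $0<\delta^2<a$. Let $v,b$ be real analytic $(1,0)$-vector fields along $F|_{\partial\Delta}$. Assume that the discs
\begin{equation}\label{gamma}
\gamma_y(\zeta)=E_{F(y)}\bigl(\delta\zeta v(y)+\delta^2\zeta^2b(y)\bigr),\qquad|y|=1,
\end{equation}
are defined for $|\zeta|\leqslant1$, and that
\begin{equation}\label{hyp}
\tfrac12\delta^2<|\gamma_y'(\zeta)|^2<2\delta^2,\qquad|(v,F')|<\tfrac9{10}|v|\,|F'|.
\end{equation}
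Then for all large $N$ there are admissible pairs $(F_N,\,q+\delta^2|y|^{2N})$ with the following properties as $N\to\infty$. The set $F_N(\D)$ is eventually contained in any given neighbourhood of $F(\D)\cup\bigcup_y\gamma_y(\D)$. The distance in $T^{1,0}X$ between $F_N'(y)/(Ny^{N-1})$ and $\gamma_y'(y^N)$ tends to $0$, uniformly for $|y|=1$.
\end{lemm}

\begin{proof}
Take $\Phi$ from (P2). For $|y|=1$, small $z\in\mathbb C^n$, and $\zeta$ in a neighbourhood of $\D$, set
$$\Gamma(y,z,\zeta)=E_{F(y)}\Bigl(E_{F(y)}^{-1}\bigl(\Phi((y,0)+z)\bigr)+\delta\zeta v(y)+\delta^2\zeta^2b(y)\Bigr).$$
This map is real analytic, and holomorphic in $(z,\zeta)$. So it extends holomorphically to $y$ in an annulus around $\partial\Delta$. We have $\Gamma(y,0,\zeta)=\gamma_y(\zeta)$ for $|y|=1$. The identity $\Gamma(y,z,0)=\Phi((y,0)+z)$ holds on the circle, hence on the annulus.

Fix radii $r_1<r_0<r_2<1$ inside the annulus. For $r_1\leqslant|y|\leqslant r_2$ and small $z,\zeta$, local inversion of $\Phi$ gives
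$$\Gamma(y,z,\zeta)=\Phi\bigl((y,0)+z+h(y,z,\zeta)\bigr),$$
where $h$ is holomorphic and $h(y,z,0)=0$. Thus $h_N(y,z)=h(y,z,y^N)$ and its $z$-derivative are $O(r_2^N)$.

The Laurent decomposition $P_++P_-$ splits a bounded holomorphic function on $\{r_1<|y|<r_2\}$ into bounded holomorphic functions on $\{|y|<r_2\}$ and on $\{|y|>r_1\}$. Both operators are bounded in the supremum norm. For large $N$, the contraction principle solves
$$z^-=-P_-\bigl(h_N(\cdot,z^-)\bigr).$$
Put $z^+=P_+(h_N(\cdot,z^-))$. Then $z^\pm=O(r_2^N)$, and $z^+=z^-+h_N(\cdot,z^-)$ on the overlap. So the formulas
$$F_N(y)=\begin{cases}\Phi\bigl((y,0)+z^+(y)\bigr),&|y|<r_2,\\ \Gamma\bigl(y,z^-(y),y^N\bigr),&r_1<|y|\leqslant1,\end{cases}$$
define a holomorphic map on $\D$. By Cauchy's estimates, $F_N\to F$ in $C^1$ on $|y|\leqslant r_0$. On $r_0\leqslant|y|\leqslant1$ we have
$$F_N'(y)=\bigl(\partial_y\Gamma+Ny^{N-1}\partial_\zeta\Gamma\bigr)(y,z^-(y),y^N)+o(1).$$
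The assertion about the derivative on $\partial\Delta$ follows. So does the assertion about the image, since $y^N$ can stay away from $0$ only if $|y|\to1$.

It remains to check (\ref{adm}). Write $q_N=q+\delta^2|y|^{2N}$, and let $Q_N=Q+\delta^2|Ny^{N-1}|^2$ be its mixed second derivative. By compactness, it suffices to verify the strict inequalities in the limit along any sequence $N\to\infty$ with
$$y_N\to y,\qquad y_N^N\to\zeta,\qquad\lambda_N:=Ny_N^{N-1}\to\lambda\in\mathbb C\cup\{\infty\}.$$
Note that $|y|=1$ unless $\lambda=0$.

Suppose $\lambda$ is finite. Then $\zeta=0$ and $Q_N(y_N)\to Q(y)+\delta^2|\lambda|^2$. The new term in $(q_N)_y$ has modulus $\delta^2|\lambda_N||y_N|^N\to0$, so the gradient inequality persists. If $\lambda=0$, then $F_N'(y_N)\to F'(y)$ and the other inequality persists too. If $\lambda\neq0$, then
$$F_N'(y_N)\to F'(y)+\lambda\gamma_y'(0).$$
By (\ref{hyp}), the squared length of this vector lies between $\frac1{10}$ and $2$ times $|F'(y)|^2+|\lambda\gamma_y'(0)|^2$. Using the boundary inequality in (\ref{adm}), we see that the limit of $|F_N'|^2/Q_N$ lies in $[\frac1{20},4]$.

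Suppose $\lambda=\infty$. Then
$$\frac{|F_N'|^2}{Q_N}\to\frac{|\gamma_y'(\zeta)|^2}{\delta^2}\in\Bigl(\frac12,2\Bigr),\qquad\frac{|(q_N)_y|^2}{Q_N}\to\delta^2|\zeta|^2<a.$$
This case includes all sequences with $|y_N|=1$, so it gives the boundary inequality as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{discs}]
Let $p$ be a smooth strictly plurisubharmonic exhaustion of $W$. Choose a regular value $c>\max_Kp$, and let $\Omega=\{p\leqslant c\}$. This is a compact set, and $\Omega\neq X$ because $X$ is not Stein. Choose $\sigma>0$ with $dp\neq0$ on $\{c\leqslant p\leqslant c+2\sigma\}$.\\

\emph{Step 1. Small discs outside $\Omega$.} We claim that there is $\delta\in(0,\sqrt a)$ with the following property. Along every smooth loop in $X\setminus\Omega$ there are continuous fields $v,b$, with $|v|=1$, for which the discs (\ref{gamma}) avoid $\Omega$ and satisfy the first condition in (\ref{hyp}). The point is that $\delta$ does not depend on the loop.

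For $x\in\{c\leqslant p\leqslant c+2\sigma\}$, write
$$p(E_x(\xi))=p(x)+2\,\mathrm{Re}\bigl(\partial p(\xi)+P_x(\xi)\bigr)+\mathcal L_x(\xi)+O(|\xi|^3).$$
Here $P_x$ is a holomorphic quadratic form and $\mathcal L_x$ is the Levi form, which is uniformly positive. Let $\nu_x$ be the shortest vector with $\partial p(\nu_x)=1$. If $|v|=1$, $\partial p(v)=0$ and $b=-P_x(v)\nu_x$, then
$$p\bigl(E_x(\delta\zeta v+\delta^2\zeta^2b)\bigr)=p(x)+\delta^2|\zeta|^2\mathcal L_x(v)+O(\delta^3|\zeta|^3)\geqslant p(x)$$
for $|\zeta|\leqslant1$ and all small $\delta$, uniformly in $x$ and $v$.

Given the loop, choose a continuous unit field $v$ along it which lies in $\ker\partial p$ wherever $p\leqslant c+\sigma$. This is possible because $\ker\partial p$ has rank $n-1\geqslant1$, complex vector bundles over arcs and circles are trivial, and the unit spheres of $T^{1,0}X$ are connected. Let $b$ be $-P_x(v)\nu_x$ multiplied by a cutoff function of $p$ which equals $1$ for $p\leqslant c+\sigma$ and vanishes for $p\geqslant c+2\sigma$. Set $b=0$ outside $W$.

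The field $b$ is bounded independently of the loop. The discs with centre in $\{p\leqslant c+\sigma\}$ avoid $\Omega$ by the inequality above. All other centres are at a definite distance from $\Omega$. So a sufficiently small $\delta$ works, which proves the claim.

For a given loop and this fixed $\delta$, both properties of the discs persist under small $C^0$ perturbations of the loop and of $v,b$.\\

\emph{Step 2. Iteration.} Start with $F(y)=E_x(\delta_1yv_0)$ and $q=\delta_1^2|y|^2$, where $x\notin\Omega$, $|v_0|=1$ and $\delta_1$ is small. This pair is admissible and avoids $\Omega$. We show that any admissible pair avoiding $\Omega$ can be replaced by another one for which $q(1)$ is larger by at least $\delta^2$.

Take $v,b$ from Step 1 for the loop $F|_{\partial\Delta}$, and let $t=F'/|F'|$. The angle condition in (\ref{hyp}) may fail for $v$. We arrange it by a preliminary application of Lemma \ref{step}.

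After a small generic perturbation, $v$ is nowhere proportional to $t$ and nowhere orthogonal to $t$. Indeed, each of these is a condition of real codimension at least two on the unit sphere. Let $\hat v$ be the multiple of $v$ by a number of modulus one for which $(\hat v,t)>0$. The unit field
$$v^*=\frac{t-\hat v}{|t-\hat v|}$$
then satisfies
$$|(v^*,t)|=|(v^*,v)|=\sqrt{\frac{1-(\hat v,t)}2}<\frac1{\sqrt2}.$$

Apply Lemma \ref{step} with a real analytic approximation of $v^*$, with $b=0$, and with a very small number in place of $\delta$. For large $N$ we get an admissible pair $(\tilde F,\tilde q)$ avoiding $\Omega$. On $\partial\Delta$, the point $\tilde F(y)$ is as close as we wish to $F(y)$, and the line $\mathbb C\tilde F'(y)$ is as close as we wish to $\mathbb Cv^*(y)$.

Now move $v,b$ to nearby real analytic fields along $\tilde F|_{\partial\Delta}$. They satisfy both conditions in (\ref{hyp}) with the number $\delta$ of Step 1, and their discs avoid $\Omega$. A second application of Lemma \ref{step} gives the required pair.

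After finitely many repetitions, we have an admissible pair avoiding $\Omega$ with $q(1)\geqslant R+1$.\\

\emph{Step 3. General position.} Take $\Phi$ from (P2) for this last disc. Consider the maps
$$F_\Pi(y)=\Phi\bigl((y,0)+\Pi(y)\bigr),$$
where $\Pi$ is a $\mathbb C^n$-valued polynomial of degree at most two with small coefficients. They are immersions on a fixed disc of radius greater than one. They avoid $\Omega$ there and still satisfy (\ref{adm}).

Evaluation at two or three distinct points is a submersion as a function of $\Pi$. By Sard's theorem, for almost every $\Pi$ the induced maps on distinct pairs and distinct triples are transverse to the diagonal of $X^2$ and to the small diagonal of $X^3$, respectively. These have codimensions $n\geqslant2$ and $2n>3$. So $F_\Pi$ has no triple points. Being an immersion, it has only finitely many double points on each compact subdisc. Rename such a map $F$. Then $(F,q)$ satisfies Condition $(D)$.

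Finally, choose $\rho>1$ close to $1$ such that no double point has a preimage on $|y|=\rho$. Then $F$ maps $\{|y|<\rho\}$ properly into $X\setminus F(\{|y|=\rho\})$, and its image is an irreducible noncompact curve disjoint from $\Omega$. By (P3), this curve has a Stein neighbourhood $W'\subset X\setminus\Omega$. The disjoint union $\{p<c\}\cup W'$ is Stein and contains $K\cup F(\D)$.
\end{proof}

\section{Non-Existence of Bounded Solution}

We now prove statement $(1)$ of Theorem \ref{main}. We may assume $\eta\leqslant1$. Let $A$ be the constant of Proposition \ref{well}, and put $I=\int_X\omega^n$.

By Vitali's covering theorem, there is a finite union $K_0$ of pairwise disjoint closed coordinate balls with $\int_{K_0}\omega^n>(1-1/A)I$. Slightly larger balls form a Stein open set $W_0\supset K_0$. Choose a smooth function $\theta:X\to[0,1]$, supported in the interior of $K_0$, with $\int_X\theta\,\omega^n>(1-1/A)I$. Set
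$$f=A-\frac{(A-1)I}{\int_X\theta\,\omega^n}\,\theta.$$
Then $f$ is smooth, $0<f\leqslant A$, and $f=A$ outside $K_0$.

Suppose that a compact set $K_{j-1}$ and a Stein open set $W_{j-1}\supset K_{j-1}$ have been chosen. Apply Proposition \ref{discs} with $a=2^{-j}\eta$ and $R=j$. It gives a pair $(F_j,q_j)$ and a Stein open set $W_j\supset K_{j-1}\cup F_j(\D)$. Apply Proposition \ref{well} with $V=W_j\setminus K_{j-1}$ to obtain $Z_j$ and $\psi_j$. Put $K_j=K_{j-1}\cup Z_j$, and continue.

The compact sets $K_0,Z_1,Z_2,\dots$ are pairwise disjoint. So every partial sum of the series
$$\psi=\sum_{j\geqslant1}\psi_j$$
satisfies $\omega+dd^c(\psi_1+\dots+\psi_j)\geqslant\omega/2$. The series converges uniformly. Therefore $\psi$ is continuous, $|\psi|\leqslant\eta$, and $\omega_\psi\geqslant\omega/2$. Since $\psi=0$ on $K_0$, we have $\int_X\theta\,\omega_\psi^n=\int_X\theta\,\omega^n$, and hence
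$$\int_Xf\,\omega_\psi^n=AI-(A-1)I=I.$$

Suppose that $\varphi$ is a bounded solution of (\ref{MA}), normalized by $\sup_X\varphi=0$. On the interior of $Z_j$ we have $f=A$ and $\psi=\psi_j$, so $\omega_\varphi^n=A\,\omega_{\psi_j}^n$ there. Proposition \ref{well} gives
$$\varphi(F_j(0))\leqslant1-j\qquad\text{for every }j.$$
This contradicts the boundedness of $\varphi$ and proves $(1)$.\qed

\section{Application}

Let $\mathcal R$ be the set of measures $\omega_\varphi^n$ with $\varphi\in PSH_\omega(X)\cap L^\infty(X)$. The remaining statements of Theorem \ref{main} describe two ways in which $\mathcal R$ differs from its counterpart for domains.\\

First, membership in $\mathcal R$ is not a local property. Let $B$ be a coordinate ball, and let $\rho$ be a potential of $\omega$ near $\overline B$. The function $v=A^{1/n}(\rho+\psi)$ is plurisubharmonic and continuous on $\overline B$, and $f\,\omega_\psi^n\leqslant(dd^cv)^n$. Ko{\l}odziej's theorem \cite{K95} says that a positive measure on $B$ dominated by $(dd^cv)^n$ is the Monge-Amp\`ere measure of a bounded plurisubharmonic function with the same boundary values as $v$. This proves $(2)$.\\

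Second, $\mathcal R$ is not stable under arbitrarily small smooth changes of density. With $f$ and $\psi$ as in Section 4, let
$$\mu_t=c_tf^t\,\omega_\psi^n,\qquad0\leqslant t\leqslant1,$$
where $c_t>0$ is chosen so that the total mass is $I$. The function $t\mapsto c_t$ is smooth, $\mu_0\in\mathcal R$, and $\mu_1\notin\mathcal R$. So for each positive integer $M$ there is an $i\in\{0,\dots,M-1\}$ with
$$\mu_{i/M}\in\mathcal R,\qquad\mu_{(i+1)/M}\notin\mathcal R.$$
Write $\mu_{i/M}=\omega_{\psi_M}^n$ with $\psi_M$ bounded. Then
$$\mu_{(i+1)/M}=f_M\,\omega_{\psi_M}^n,\qquad f_M=\frac{c_{(i+1)/M}}{c_{i/M}}\,f^{1/M},$$
and $f_M\to1$ in $C^\infty(X)$ as $M\to\infty$. This proves $(3)$ and completes the proof of Theorem \ref{main}.\qed

\begin{rema}
In particular, the bounded subsolution problem has a negative answer for every value greater than $1$ of the constant in the domination. By the result of \cite{DDG} recalled in the introduction, none of the functions $\psi$ and $\psi_M$ above is H\"older continuous.
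\end{rema}

\end{document}
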